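\documentclass[letterpaper,11pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amsthm,amssymb,parskip,algorithm,hyperref}
\usepackage[noend]{algpseudocode}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\fin}{\mathrm{end}}
\newcommand{\QPar}{\mathbf{QPar}}

\title{A Sharp Hierarchy of Quantum Memory,\\ and the Memory Cost of Shadow Tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

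\begin{document}
\maketitle

\begin{abstract}
An algorithm receives copies of an unknown $n$-qubit state one at a time. Between copies it may keep $S$ qubits, coherent for the entire run, and any amount of classical data. Raising $S$ from $0$ to $n$ is known to save exponentially many copies for some tasks. Chen, Cotler, Huang and Li asked in 2021 whether this continues: is there, for every $k$, a task that is hard with $kn$ qubits and easy with $\mathrm{poly}(k,n)$ qubits?

We answer this in a sharp form. For every fixed $k\ge2$ and $\gamma>0$ there is a testing task that is solved in polynomial time by Clifford measurements of $k$ copies at a time, and hence with $(k-1)n$ qubits of memory, but requires $2^{\Omega(n)}$ copies with $(k-1-\gamma)n$ qubits. The construction is a quantum version of the keyed parity property with which Adar and Fischer separated the bounded-memory models of Huge Object testing.

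The same tools determine the memory needed for sample-efficient shadow tomography up to a logarithmic factor. Estimating $M$ observables to within $\eps$ from $T$ copies requires $\Omega(n\log M/(\eps^2\log T))$ qubits whenever $n\le T\le2^{c\min\{n,\sqrt{\log M}\}}$, while $O(n\log M/\eps^2)$ qubits suffice.
\end{abstract}

\section{Introduction}

Quantum state testing is the study of algorithms that make decisions about an unknown state $\rho$ from independent copies of it. Since a measurement disturbs the copy that it reads, the number of copies can depend dramatically on how much quantum information the algorithm can store. The standard example is the estimation of $|\Tr(P\rho)|$ for all $n$-qubit Pauli operators $P$. This takes $O(n)$ copies if one copy can be stored until the next arrives, and $2^{\Omega(n)}$ copies without quantum memory \cite{HKP21}.

Memories smaller than one copy are by now well understood. With $S\le n$ qubits, the Pauli task requires $\Omega(2^{(n-S)/3})$ copies \cite{CCHL21a}. For Pauli estimation the exponent was improved to $n-S$ in \cite{CGY24}, for memories with a limited lifetime, and in \cite{TS26}, for persistent ones. Bounds for purity testing and stabilizer testing with persistent memory appear in \cite{AS26}. All of these tasks become easy at $S=n$.

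Larger memories are the subject of a question of Chen, Cotler, Huang and Li \cite[Discussion]{CCHL21b}, who asked for a \emph{hierarchy of quantum memory advantage}: tasks that are feasible with $\mathrm{poly}(k,n)$ qubits and infeasible with $kn$ qubits. A closely related question concerns \emph{shadow tomography} \cite{Aar18}, the estimation of $M$ arbitrary observables. The known algorithms that use $\mathrm{poly}(n,\log M,1/\eps)$ copies store many copies at once. To our knowledge, it had not been ruled out that $n$ qubits of memory suffice for this task as well.

\subsection{Memory notions in quantum state testing}

There are two ways to say that an algorithm ``holds $k$ copies''. A \emph{$k$-copy} algorithm measures its input in batches of size $k$, and only classical data passes between batches. An algorithm with \emph{persistent memory} is limited only in its number of qubits. It may keep one copy indefinitely, keep fragments of many copies, or merge exponentially many copies into a single register.

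For the first notion a hierarchy is known. A coarse one was proved in \cite{CCHL21b}. Exponential separations between $k-1$ and $k$ copies were then obtained by Ye, Liu and Deng \cite{YLD25}, for estimating $\Tr(\rho^kO)$, and by N\"oller, Tran, Gachechiladze and Kueng \cite{NTGK25}, for Weyl--Heisenberg observables. An early lower bound on the batch size, for coset states, is due to Hallgren et al.\ \cite{HMRRS10}. Such bounds do not carry over to persistent memory. For example, $\Tr(\rho^k)$ can be estimated for every $k$ while keeping only one copy and a control qubit \cite{YS21}.

A similar distinction arises in classical property testing. In the Huge Object model a sample is a long string that is accessed by queries. Adar and Fischer \cite{AF23} showed there that a sliding window of $k$ samples can be exponentially stronger than a freely managed memory of $k-1$ samples. In their property every sample carries a random \emph{key}, together with one share of a parity check for every $k$-set of keys that contains its own. The location of the relevant share depends on all $k$ keys. An algorithm that drops a sample before seeing the last key must therefore guess which shares to read.

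We carry this idea over to quantum states, where the choice of a measurement takes the place of the choice of a query. It yields the hierarchy requested in \cite{CCHL21b}, with the easy side in the weaker of the two models and the hard side in the stronger one.

\subsection{Organization of the paper}

Section \ref{sec:prelim} defines the models, and Section \ref{sec:overview} describes the results and the ideas behind them. Section \ref{sec:tools} proves two general lemmas. They are used for the hierarchy in Section \ref{sec:hier} and for shadow tomography in Section \ref{sec:shadow}. The last two sections can be read independently.

\section{Foundational preliminaries}\label{sec:prelim}

Logarithms are binary, $[T]=\{1,\ldots,T\}$, and $\|\cdot\|_p$ is the Schatten $p$-norm. A subscript in $O_k(\cdot)$ or $\Omega_k(\cdot)$ means that the hidden constant depends only on $k$. For Pauli operators $P$ and $Q$ we write $\langle P,Q\rangle=1$ if they commute and $\langle P,Q\rangle=-1$ otherwise.

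\subsection{Restricted models}

\begin{definition}[Instrument]
An \emph{instrument} on a space $\mathcal H$ with \emph{output dimension} $D$ is a finite family of linear maps $K_\tau:\mathcal H\to\mathbb C^D$ with $\sum_\tau K_\tau^\dagger K_\tau=I$. The index $\tau$ is its classical outcome.
\end{definition}

\begin{definition}[$S$-qubit algorithm, see \cite{CCHL21a}]
An \emph{$S$-qubit algorithm} that uses $T$ copies has a memory of $S$ qubits, initially $\ket0$. In step $t\in[T]$ it applies an instrument with output dimension $2^S$ to its memory and the $t$th copy, and the output becomes the new memory. The instrument may depend on all earlier outcomes. At the end the memory is measured, and the answer is a function of all outcomes.
\end{definition}

Random coins and general quantum operations are covered by recording their Kraus indexes as outcomes. Time, classical memory and the workspace inside a step are unrestricted. In particular, appending maximally mixed qubits to every copy does not help an algorithm, since it can generate them by itself.

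\begin{definition}[$k$-copy algorithm]
A \emph{$k$-copy algorithm} repeatedly measures $k$ fresh copies jointly and keeps only the classical outcomes.
\end{definition}

Every $k$-copy algorithm for $n$-qubit states is a $(k-1)n$-qubit algorithm.

\subsection{The tasks}

\begin{definition}[Test]
A \emph{test} for a family $\mathcal F$ of $n$-qubit states accepts every $\rho\in\mathcal F$ with probability at least $\frac23$, and accepts the maximally mixed state with probability at most $\frac13$. It has \emph{one-sided error} if it always accepts the members of $\mathcal F$.
\end{definition}

\begin{definition}[Shadow tomography]
Let $G_1,\ldots,G_M$ be known Hermitian operators of norm at most $1$ on $n$ qubits. An algorithm performs \emph{$\eps$-shadow tomography} for them if for every $\rho$, with probability at least $\frac23$, it estimates all the values $\Tr(G_i\rho)$ to within $\eps$.
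\end{definition}

\section{Overview of results and methods}\label{sec:overview}

\subsection*{The memory hierarchy}

\begin{theorem*}[Informal, combined statement of Theorems \ref{th:lower} and \ref{th:upper}]
Fix $k\ge2$. For all sufficiently large $\Delta\le n$ there is a family of $n$-qubit states that has a polynomial-time $k$-copy test using $O(n)$ copies, but for which every test with $(k-1)n-\Delta$ qubits of memory uses $2^{\Omega(\Delta)}$ copies.
\end{theorem*}

Thus the obvious way to implement a $k$-copy measurement, storing $k-1$ copies untouched, is essentially optimal in general. It follows that $bn$ qubits are exponentially stronger than $an$ qubits for all real $0\le a<b$ (Corollary \ref{cor:hier}).

\paragraph{The missing key}
A copy consists of a classical key $y$ and a data register, which has many hidden Pauli stabilizers. For every suitable $k$-tuple of keys, each of the $k$ registers has a stabilizer that serves as its share. The product of the shares can be measured without knowing them, but the basis for doing so depends on all $k$ keys. We show that an algorithm that compresses the first $k-1$ registers can in effect be prepared for only $k-2$ values of the last key, out of exponentially many. This is the counterpart of the ``no useful queries'' lemma of \cite{AF23}.

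\paragraph{Packing the shares}
In \cite{AF23} a sample is long enough to hold an independent share for every tuple. Here $n$ qubits must serve exponentially many tuples. We therefore derive the shares from a random polynomial in $k$ variables, and give each key a restriction of this polynomial, as in the key predistribution scheme of Blundo et al.\ \cite{BDH92}. This creates unintended stabilizers, namely the products of shares. A rank argument shows that any combination of them that contains no complete check needs a memory proportional to the number of copies involved.

\paragraph{Analysis method}
We expand $\rho^{\otimes T}$ around the maximally mixed state, and cut every term at the moment that its $J$th nontrivial factor arrives. This is the decomposition that Forbes and Kelley \cite{FK18} used for branching programs. Whatever follows the cut is a physical process and cannot increase the trace norm. It remains to bound the effect of $J$ copies on a single instrument of small output dimension, and for this the amount of classical data is irrelevant.

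\subsection*{Shadow tomography}

\begin{theorem*}[Informal, combined statement of Theorems \ref{th:shadow-lower} and \ref{th:shadow-upper}]
Shadow tomography from $T$ copies requires $\Omega(n\log M/\log T)$ qubits of memory for $n\le T\le\min\{2^n,M\}^c$. If also $\log^2T\le c\log M$, then it requires $\Omega(n\log M/(\eps^2\log T))$ qubits. Conversely, $O(n\log M/\eps^2)$ qubits and $\mathrm{poly}(n,\log M,1/\eps)$ copies suffice.
\end{theorem*}

For example, with polynomially many copies and constant $\eps$, the magnitudes of the $4^n$ Pauli expectations can be estimated using $n$ qubits, whereas $4^n$ general observables need $\widetilde\Theta(n^2)$ qubits. The lower bound again uses keyed states, now with nearly independent Pauli operators attached to different keys. The upper bound is a rearrangement of the algorithm of Chen, O'Donnell, Pelecanos and Wright \cite{COPW26}, and we include it only to show tightness.

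\subsubsection*{Remaining open problems}

We do not know whether the factor $\log T$ between the two bounds for shadow tomography can be removed. The constant in the exponent of Theorem \ref{th:lower} is $k^{-O(k)}$, and it would be interesting to have an equally sharp hierarchy for $k$ polynomial in $n$. Finally, our hard states are highly mixed, and we leave open what happens when the input is promised to be pure.

\section{Additional preliminaries}\label{sec:tools}

\subsection{What an instrument can see}

\begin{definition}[Weight and visibility]
For a Hermitian operator $Y$ and an instrument $\mathcal I=\{K_\tau\}$ on $\mathcal H$, let
\[\wt(Y)=\frac{\|Y\|_1}{\dim\mathcal H},\qquad \|Y\|_{\mathcal I}=\frac1{\dim\mathcal H}\sum_\tau\|K_\tau YK_\tau^\dagger\|_1 .\]
\end{definition}

The weight is multiplicative under tensor products, and $\|\cdot\|_{\mathcal I}$ is a seminorm. The next lemma bounds this seminorm using a classical random variable. Its first step is the usual collision-entropy bound on the trace norm \cite{Ren05}, and the quantity $\Tr(RYRY)$ for a low-rank $R$ also appears in \cite{TS26}.

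\begin{lemma}[Pauli sample of an instrument]\label{lem:sample}
For every instrument $\mathcal I$ on a system of qubits, with output dimension $D$, there are a bilinear form $\Gamma$ on Hermitian operators and a random Pauli string $Q$ with the following properties.
\begin{enumerate}
\item[(a)] $\|Y\|_{\mathcal I}^2\le\Gamma(Y,Y)$ for every Hermitian $Y$.
\item[(b)] For signed Pauli strings $P,P'$, we have $|\Gamma(P,P')|\le1$ and $\Gamma(P,P)=\E_Q\langle P,Q\rangle$.
\item[(c)] If $2s$ Pauli operators have the commutation relations of the $X$ and $Z$ operators of $s$ qubits, then every fixed pattern of their commutation signs with $Q$ has probability at most $D2^{-s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $\tau$ with probability $\|K_\tau\|_2^2/\dim\mathcal H$, and let $R=(K_\tau^\dagger K_\tau)^{1/2}/\|K_\tau\|_2$. Then $R\succeq0$, $\Tr R^2=1$ and $\operatorname{rank}R\le D$. Set $\Gamma(Y,Y')=\E_\tau\Tr(RYRY')$. Given $\tau$, draw $Q$ with probability $(\Tr RQ)^2/\dim\mathcal H$. These probabilities sum to $\Tr R^2=1$.

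By the polar decomposition, $\|Y\|_{\mathcal I}=\E_\tau\|RYR\|_1$. By H\"older's inequality,
\[\|RYR\|_1\le\|R^{1/2}\|_4^2\,\|R^{1/2}YR^{1/2}\|_2=\sqrt{\Tr(RYRY)},\]
so (a) follows from Jensen's inequality. For (b), note that $|\Tr(RPRP')|\le\|RP\|_2\|RP'\|_2=1$, and expand $R$ in the Pauli basis to evaluate $\Tr(RPRP)$.

For (c), conjugating by a Clifford unitary lets us assume that the operators are the $X$ and $Z$ operators of the first $s$ qubits. The event then states that $Q$ restricts to a given string $Q_0$ on these qubits. Given $\tau$, its probability is
\[2^{-s}\left\|\Tr_{1,\ldots,s}\big(R(Q_0\otimes I)\big)\right\|_2^2\le2^{-s}\|R\|_1^2\le2^{-s}D.\qedhere\]
\end{proof}

\subsection{Keyed states}

\begin{definition}[Keyed state]
A \emph{keyed state} has the form $\rho=\E_y\left[\proj y\otimes(I+O_y)/d\right]$. Here the \emph{key} $y$ is a uniform $\ell$-bit string, and every $O_y\succeq-I$ is a traceless Hermitian operator on a $d$-dimensional \emph{data register}.
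\end{definition}

Note that $\wt(I+O_y)=1$, and so $\wt(O_y)\le2$. The maximally mixed state is the case $O_y=0$.

Consider an $S$-qubit algorithm, and condition on the keys $y_1,\ldots,y_T$ of its copies. Its first $t$ steps form an instrument on the first $t$ data registers. This instrument has output dimension $2^S$ and depends only on $y_1,\ldots,y_t$. We denote its seminorm by $\|\cdot\|_t$. The entire run, including the last measurement, is an instrument with output dimension $1$, whose seminorm we denote by $\|\cdot\|_\fin$.

The steps after time $t$ form a quantum channel that acts on the outcomes so far, the memory and the later registers. Channels do not increase the trace norm. Hence, for $Y$ on the first $t$ registers and $Y'$ on the following ones up to a later time $t'$ (possibly $t'=\fin$),
\begin{equation}\label{eq:dp}
\|Y\otimes Y'\|_{t'}\le\|Y\|_t\,\wt(Y')\le\wt(Y)\wt(Y').
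\end{equation}

For $B\subseteq[T]$, let $O_B$ act as $O_{y_t}$ on register $t$ for every $t\in B$, and as the identity elsewhere.

\begin{lemma}[Cutting lemma]\label{lem:cut}
For every $J\ge1$ and every sequence of keys, the conditional acceptance probabilities on $\rho$ and on the maximally mixed state differ by at most
\[\Big\|\sum_{0<|B|<J}O_B\Big\|_\fin+\sum_{t=1}^T\Big\|\sum_{|B|=J,\ \max B=t}O_B\Big\|_t .\]
\end{lemma}

\begin{proof}
The difference is at most $\|\bigotimes_t(I+O_{y_t})-I\|_\fin$. Expand the product and, as in \cite{FK18}, group the sets of size at least $J$ by their $J$ smallest members:
\[\bigotimes_{t=1}^T(I+O_{y_t})-I=\sum_{0<|B|<J}O_B+\sum_{t=1}^T\Big(\sum_{|B|=J,\ \max B=t}O_B\Big)\otimes\bigotimes_{s>t}(I+O_{y_s}).\]
Now apply \eqref{eq:dp}, using $\wt(I+O_{y_s})=1$.
\end{proof}

\section{The memory hierarchy}\label{sec:hier}

\subsection{The quantum parity family}

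Fix $k\ge2$ and integers $\Delta\le n$, where $\Delta$ is sufficiently large in terms of $k$. Set
\[J=2k^2,\quad m=J^k,\quad \ell=\Big\lfloor\frac{\Delta}{2mJ+3}\Big\rfloor,\quad r=\Big\lfloor\frac n\ell\Big\rfloor-1,\quad q=2^\ell,\quad d=q^r.\]
Since $r\ge2mJ+2$, $r\ell>n-2\ell$ and $(2k+mk)\ell\le\Delta$, we have
\begin{equation}\label{eq:par}
d\ge q^{2mJ+2}\qquad\text{and}\qquad2^{(k-1)n-\Delta}\le d^{k-1}q^{-mk}.
\end{equation}
Let $\F$ be the field of size $q$, and let $V=\F^r$. A key is an element of $\F$, and the data register has the basis $\{\ket w:w\in V\}$. The remaining $n-(r+1)\ell$ qubits are maximally mixed, and we ignore them.

Let $\chi(a)=(-1)^{\tr a}$, where $\tr:\F\to\F_2$ is the field trace. Up to phases, the Pauli strings on the data register are the operators $X^aZ^b$ for $a,b\in V$, where $X^a\ket w=\ket{w+a}$ and $Z^b\ket w=\chi(b\cdot w)\ket w$.

For a quadratic form $g(w)=\sum_{i\le j}g_{ij}w_iw_j$ over $\F$, let
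\[\hat g(u,w)=g(u+w)+g(u)+g(w)=\sum_{i<j}g_{ij}(u_iw_j+u_jw_i).\]
It follows that for a uniformly random $g$ and fixed vectors $u^{(i)},a^{(i)}$,
\begin{equation}\label{eq:wedge}
\E_g\,\chi\Big(\sum_i\hat g(u^{(i)},a^{(i)})\Big)=\mathbf 1\Big[\sum_iu^{(i)}\wedge a^{(i)}=0\Big].
\end{equation}
Recall that for $a\ne0$, the exterior product $u\wedge a$ determines $u$ up to adding a multiple of $a$.

Let $W_g(u)$ be the conjugate of $X^u$ by the diagonal unitary $\ket w\mapsto\chi(g(w))\ket w$. It is a signed Pauli string that satisfies $W_g(u)W_g(u')=W_g(u+u')$, and
\begin{equation}\label{eq:W}
W_g(u)\ket w=\chi\big(g(u)+\hat g(u,w)\big)\ket{w+u},\qquad\langle W_g(u),X^aZ^b\rangle=\chi\big(u\cdot b+\hat g(u,a)\big).
\end{equation}

\begin{definition}[Roles and coefficients]
Partition $\F$ into $F_1,\ldots,F_k$ according to the binary value of a key modulo $k$, so that $|F_i|\ge q/(2k)$. The keys in $F_i$ have \emph{role} $i$. For $A=(A_1,\ldots,A_k)\in F_1\times\cdots\times F_k$, let $\lambda(A)\in\F^k$ be the unique vector with
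\begin{equation}\label{eq:lambda}
\lambda_1=1\qquad\text{and}\qquad\sum_{i=1}^k\lambda_i^2A_i^j=0\quad\text{for }0\le j\le k-2.
\end{equation}
\end{definition}

Existence and uniqueness hold because the $A_i$ are distinct and squaring is a bijection of $\F$. By Lagrange interpolation, $\lambda_i^2$ is proportional to $\prod_{s\ne i}(A_i+A_s)^{-1}$. In particular no $\lambda_i$ vanishes.

\begin{definition}[Share indexes]
Let $\mathcal P$ be the $m$-dimensional space of polynomials in $\F[Y_1,\ldots,Y_k]$ whose degree in every variable is less than $J$. For $A\in\F^k$ let $\mathrm{ev}_A\in\mathcal P^*$ be the evaluation at $A$. For a key $y$ of role $i\ne1$, let $E_y$ be the $\F$-span of $\{\mathrm{ev}_A:A_i=y\}$. For a key of role $1$, let $E_y$ consist of the members $\alpha$ of the corresponding span that satisfy $\alpha(1)\in\F_2$.
\end{definition}

Every $E_y$ is an additive group of size at most $q^m$. Because of the condition on role $1$, every tuple of keys will have a single check, rather than one for each multiple of $\lambda(A)$.

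\begin{definition}[The family $\QPar_{k,\Delta}$]
A \emph{secret} is a tuple $x=(U,g_0,\ldots,g_{k-2})$. The $g_j$ are quadratic forms on $V$, and $U=\sum_\mu U_\mu\mu$ is a polynomial with coefficients $U_\mu\in V$, where $\mu$ ranges over the monomials of $\mathcal P$. We write $\alpha(U)=\sum_\mu\alpha(\mu)U_\mu$, and define
\[g^y=\sum_{j=0}^{k-2}y^jg_j,\qquad P_{y,\alpha}=W_{g^y}(\alpha(U)),\qquad O_y=\sum_{\alpha\in E_y\setminus\{0\}}P_{y,\alpha}.\]
The secret is \emph{regular} if the $U_\mu$ are linearly independent. The family $\QPar_{k,\Delta}$ consists of the keyed states $\rho_x$ given by these operators, for all regular $x$.
\end{definition}

These are indeed states. The operator $I+O_y$ is the sum over a representation of the group $E_y$, so it is $|E_y|$ times the projector onto the vectors fixed by all $P_{y,\alpha}$. For a regular secret $\alpha(U)\ne0$ whenever $\alpha\ne0$, so $O_y$ is traceless. A uniformly random secret is irregular with probability at most $q^m/d$, and even then $\wt(O_y)\le q^m$.

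\subsection{Exponential lower bound for $\QPar_{k,\Delta}$}

\begin{theorem}\label{th:lower}
For every $k\ge2$ there are $c_k>0$ and $\Delta_k$ such that for $\Delta_k\le\Delta\le n$, every test for $\QPar_{k,\Delta}$ with $S\le(k-1)n-\Delta$ qubits of memory uses at least $2^{c_k\Delta}$ copies.
\end{theorem}

Fix such an algorithm, and let $D=2^S$. Also fix $B\subseteq[T]$ with $0<|B|\le J$. Following Lemma \ref{lem:cut}, we write $\|\cdot\|_*$ for $\|\cdot\|_{\max B}$ if $|B|=J$, and for $\|\cdot\|_\fin$ otherwise. Let $\mathcal D$ be the event that the keys of $B$ are distinct. In the following lemmas $x$ is uniform over all secrets, regular or not.

\begin{definition}[Teams and checks]
A \emph{team} is a set $H\subseteq B$ with exactly one key of every role. Let $A$ be the tuple of its keys, ordered by role, and for $t\in H$ let $\lambda_t$ be the corresponding entry of $\lambda(A)$. The \emph{check} of $H$ is the Pauli operator
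\[C_H=\bigotimes_{t\in H}P_{y_t,\lambda_t\mathrm{ev}_A}=\bigotimes_{t\in H}W_{g^{y_t}}(\lambda_tU(A)).\]
A \emph{term} is a sequence $\alpha=(\alpha_t)_{t\in B}$ with $\alpha_t\in E_{y_t}\setminus\{0\}$, and its operator is $P_\alpha=\bigotimes_{t\in B}P_{y_t,\alpha_t}$. The term \emph{completes} $H$ if $\alpha_t=\lambda_t\mathrm{ev}_A$ for all $t\in H$. It is \emph{incomplete} if it completes no team.
\end{definition}

For a collection $\mathcal M$ of pairwise disjoint teams, let $C_{\mathcal M}=\bigotimes_{H\in\mathcal M}C_H\otimes\bigotimes_{t\in B\setminus\bigcup\mathcal M}O_{y_t}$.

\begin{observation}\label{obs:ie}
If $\mathcal D$ holds, then $O_B=\sum_{\alpha\ \mathrm{incomplete}}P_\alpha-\sum_{\mathcal M\ne\emptyset}(-1)^{|\mathcal M|}C_{\mathcal M}$.
\end{observation}

\begin{proof}
A nonzero multiple of $\mathrm{ev}_A$ determines $A$, and $A$ determines the team. Hence the teams completed by any one term are pairwise disjoint. Also, $C_{\mathcal M}$ is the sum of $P_\alpha$ over the terms that complete all teams of $\mathcal M$, and $C_\emptyset=O_B$. The claim follows by inclusion--exclusion.
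\end{proof}

We bound the two sums separately.

\subsubsection*{Terms that contain a check}

\begin{lemma}[Missing key lemma]\label{lem:key}
Condition on the roles of the keys of $B$, and let $\mathcal M$ be a nonempty collection of disjoint teams. Then $\E\left[\mathbf 1_{\mathcal D}\|C_{\mathcal M}\|_*\right]=O_k(q^{-1/2})$, where the expectation is over the keys and the secret.
\end{lemma}

\begin{proof}
Take $H\in\mathcal M$, and let $t^*=\max H$ and $H'=H\setminus\{t^*\}$. Fix all keys except $y=y_{t^*}$, which remains uniform in a set of size at least $q/(2k)$. We may assume that the keys of $B\setminus\{t^*\}$ are distinct.

\paragraph{Isolating the team}
We generate the secret in two stages. First draw a uniform $x=(U,g_0,\ldots,g_{k-2})$. Let $V_0$ be the span of the $U_\mu$, and let $\pi:V\to V/V_0$ be the quotient map. Then draw a uniform $v\in V$ and independent uniform quadratic forms $f_0,\ldots,f_{k-2}$ on $V/V_0$. The secret that we use is
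\[x'=(U+vp,\ g_0+f_0\circ\pi,\ \ldots,\ g_{k-2}+f_{k-2}\circ\pi),\qquad\text{where }p=\prod_{s\in B\setminus H}\big(Y_{\mathrm{role}(y_s)}+y_s\big)\in\mathcal P.\]
It is again uniform.

For $s\in B\setminus H$ and $\alpha\in E_{y_s}$ we have $\alpha(p)=0$, so $\alpha(U+vp)=\alpha(U)\in V_0$. The forms $f_j\circ\pi$ are invariant under shifts by $V_0$. Therefore $P_{y_s,\alpha}$ is the same for $x$ and for $x'$. This means that $C_{\mathcal M}=C_H\otimes L$, where $L$ is a tensor product over the registers outside $H$ that does not depend on $y$, $v$ or the $f_j$. On the other hand, under $\mathcal D$ the key tuple $A$ of $H$ has $p(A)\ne0$. So $u=U(A)+vp(A)$ is uniform in $V$, given $x$, $y$ and the $f_j$.

Fix $x$. Let $C'$ be the part of $C_H$ on $H'$, and let $L_<$ and $L_>$ be the parts of $L$ before and after $t^*$. By \eqref{eq:dp},
\[\|C_{\mathcal M}\|_*\le\wt(L_>)\,\|C'\otimes L_<\|_{t^*-1}.\]
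Expand $L_<$ in an orthonormal eigenbasis. Inserting an eigenvector into the instrument of the first $t^*-1$ steps gives an instrument $\mathcal J$ on the registers of $H'$, with output dimension $D$. Thus $\|C_{\mathcal M}\|_*$ is at most $\wt(L)$ times a convex combination of values $\|C'\|_{\mathcal J}$. Neither the instruments nor the coefficients depend on $y$, $u$ or the $f_j$. Since $\E_x\wt(L)\le2^J+q^{mJ}q^m/d\le2^J+1$, it suffices to prove that for every such instrument,
\begin{equation}\label{eq:goal}
\E_{y,u,f}\left[\mathbf 1_{\mathcal D}\|C'\|_{\mathcal J}^2\right]=O_k(1/q).
\end{equation}

\paragraph{Guessing the last key}
Let $Q=\bigotimes_{t\in H'}X^{a_t}Z^{b_t}$ be the Pauli sample of $\mathcal J$. By Lemma \ref{lem:sample} we have $\|C'\|_{\mathcal J}^2\le\E_Q\langle C',Q\rangle$, and by \eqref{eq:W},
\[\langle C',Q\rangle=\chi\Big(\sum_{t\in H'}\lambda_te_t(u)+\sum_{j=0}^{k-2}\hat f_j\big(\pi u,\pi a^{(j)}\big)\Big),\]
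where $e_t(u)=u\cdot b_t+\hat g^{y_t}(u,a_t)$ and $a^{(j)}=\sum_{t\in H'}\lambda_ty_t^ja_t$. The $\F$-linear functionals $e_t$ do not depend on $y$. We fix $Q$ and average $\mathbf 1_{\mathcal D}\langle C',Q\rangle$ over $y$, $u$ and $f$.

\emph{Case I: some $a_t$ is outside $V_0$.} The square matrix $(\lambda_ty_t^j)_{j,t}$ is invertible, so $\pi a^{(j)}\ne0$ for some $j$. By \eqref{eq:wedge}, the average over $f_j$ vanishes unless $\pi u$ is a multiple of $\pi a^{(j)}$. This has probability at most $q^{m+1}/d\le1/q$.

\emph{Case II: all $a_t$ are in $V_0$ and all $e_t$ vanish.} Here $a_t$ determines $b_t$, so there are at most $q^{m(k-1)}$ such strings $Q$. By Lemma \ref{lem:sample}(c) and \eqref{eq:par}, each has probability at most $D/d^{k-1}\le q^{-mk}$. Together they contribute at most $1/q$.

\emph{Case III: all $a_t$ are in $V_0$ and some $e_t$ is nonzero.} The average over $u$ vanishes unless $\sum_t\lambda_te_t=0$. Choose $w\in V$, independently of $y$, such that not all $e_t(w)$ vanish. Squaring the equality $\sum_t\lambda_te_t(w)=0$ and substituting the formula for $\lambda_t^2$ gives
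\[\sum_{t\in H'}\frac{\kappa_t\,e_t(w)^2}{y+y_t}=0,\qquad\text{where }\kappa_t=\prod_{s\in H'\setminus\{t\}}(y_t+y_s)^{-1}.\]
The left side is a nonzero rational function of $y$, whose numerator has degree at most $k-2$. So at most $k-2$ keys $y$ satisfy the equality, and their probability is at most $2k^2/q$.

The three cases together prove \eqref{eq:goal}.
\end{proof}

\subsubsection*{Incomplete terms}

For a term $\alpha$, define two subspaces of $\F^B$:
\[\mathcal X=\{(\alpha_t(p))_{t\in B}:p\in\mathcal P\},\qquad\mathcal Z=\operatorname{span}\{(y_t^j\xi_t)_{t\in B}:\xi\in\mathcal X,\ 0\le j\le k-2\}.\]
The \emph{rank} of $\alpha$ is the rank of the standard pairing between them, that is, $\dim\mathcal X-\dim(\mathcal X\cap\mathcal Z^\perp)$. As we show below, it bounds from below the number of registers that are needed to retain $P_\alpha$.

\begin{lemma}[Rank lemma]\label{lem:rank}
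If $\mathcal D$ holds, then every incomplete term has rank at least $|B|/(2k)$.
\end{lemma}

\begin{proof}
For every $i$ choose a set of $J$ field elements that includes the keys of role $i$ in $B$. The evaluations at the points of the product grid form a basis of $\mathcal P^*$. Write $\alpha_t=\sum_A\xi^A_t\,\mathrm{ev}_A$ in this basis, so that the vectors $\xi^A\in\F^B$ span $\mathcal X$. By Lagrange interpolation, if $y_t$ has role $i$ then $\xi^A_t\ne0$ implies $A_i=y_t$. Hence the support of $\xi^A$ contains at most one index of every role.

View the nonempty supports as the edges of a hypergraph on $B$. They have size at most $k$, and they cover $B$ because no $\alpha_t$ vanishes. Both $\mathcal X$ and $\mathcal Z$ are direct sums over the connected components, so the rank is additive. It suffices to show that a component $B'$, with spaces $\mathcal X',\mathcal Z'\subseteq\F^{B'}$, has rank at least $|B'|/(2k)$.

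The supports of a basis of $\mathcal X'$ chosen among the $\xi^A$ cover $B'$, so $\dim\mathcal X'\ge|B'|/k$. Every $z\in\mathcal Z'^\perp$ satisfies
\begin{equation}\label{eq:edge}
\sum_{t\in B'}z_t\,\xi^A_t\,y_t^j=0\qquad\text{for all }A\text{ and }0\le j\le k-2.
\end{equation}
If $z$ vanishes at one vertex of an edge, then at most $k-1$ summands remain in the equations of this edge. By the Vandermonde determinant $z$ then vanishes on the entire edge, and by connectivity it vanishes on $B'$. Thus $\dim\mathcal Z'^\perp\le1$. If $\dim\mathcal X'\ge2$, the rank is therefore at least $\dim\mathcal X'-1\ge|B'|/(2k)$.

Suppose that $\dim\mathcal X'=1$. Then all edges of the component equal $B'$, so $|B'|\le k$ and we only need to exclude rank $0$. Let $\xi^A$ span $\mathcal X'$. If the rank is $0$, then \eqref{eq:edge} holds for $z=\xi^A$, that is, $\sum_t(\xi_t^A)^2y_t^j=0$ for $0\le j\le k-2$. This forces $|B'|=k$. So $B'$ is a team with key tuple $A$, and $\xi^A$ is proportional to $\lambda(A)$. No other grid point can have the edge $B'$, hence $\alpha_t=\xi_t^A\mathrm{ev}_A$ for $t\in B'$. For the index $t$ of role $1$ we have $\xi_t^A=\alpha_t(1)\in\F_2\setminus\{0\}$, so the proportionality factor is $1$. Thus $\alpha$ completes $B'$, a contradiction.
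\end{proof}

\begin{lemma}\label{lem:incomplete}
For every key sequence satisfying $\mathcal D$ and every incomplete term, $\E_x\|P_\alpha\|_*\le\sqrt{2q/d}$.
\end{lemma}

\begin{proof}
Let $Q=\bigotimes_tX^{a_t}Z^{b_t}$ be the Pauli sample of the instrument that defines $\|\cdot\|_*$. It is independent of $x$, and by Lemma \ref{lem:sample} it suffices to show that $\E_Q\E_x\langle P_\alpha,Q\rangle\le2q/d$. By \eqref{eq:W},
\[\langle P_\alpha,Q\rangle=\chi\Big(\sum_\mu U_\mu\cdot b^{(\mu)}+\sum_{j,\mu}\hat g_j(U_\mu,a^{(j,\mu)})\Big),\]
where $b^{(\mu)}=\sum_{t\in B}\alpha_t(\mu)b_t$ and $a^{(j,\mu)}=\sum_{t\in B}y_t^j\alpha_t(\mu)a_t$.

Suppose that some $a^{(j,\mu)}$ is nonzero. By \eqref{eq:wedge}, the average over $g_j$ vanishes unless $\sum_{\mu'}U_{\mu'}\wedge a^{(j,\mu')}=0$. Given the other coefficients of $U$, at most $q$ values of $U_\mu$ satisfy this, so the average over $x$ is at most $q/d$. If all $a^{(j,\mu)}$ vanish, then the average over $U$ is zero unless all $b^{(\mu)}$ vanish as well.

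It remains to bound the probability that all these vectors vanish. In that case $Q$ commutes with $\bigotimes_tX^{\xi_tu}$ and with $\bigotimes_tZ^{\zeta_tv}$ for all $\xi\in\mathcal X$, $\zeta\in\mathcal Z$ and $u,v\in V$. The commutation sign between these two operators is $\chi((\xi\cdot\zeta)(u\cdot v))$. Let $h$ be the rank of $\alpha$. Choose $h$ biorthogonal pairs $(\xi,\zeta)$, and let $u$ and $v$ range over two $\F_2$-bases of $V$ that are dual under $\tr(u\cdot v)$. The resulting operators have the commutation relations of $hr\ell$ qubits. By Lemma \ref{lem:sample}(c), the probability is at most $d^{-h}$ times the output dimension.

Now apply Lemma \ref{lem:rank}. If $|B|=J$, then $h\ge k$ and the output dimension is $D\le d^{k-1}$. Otherwise $h\ge1$ and the output dimension is $1$. In both cases the probability is at most $1/d$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th:lower})]
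There are at most $q^{mJ}$ terms and $O_k(1)$ collections $\mathcal M$. Observation \ref{obs:ie}, Lemmas \ref{lem:key} and \ref{lem:incomplete}, and \eqref{eq:par} give
\[\E\left[\mathbf 1_{\mathcal D}\|O_B\|_*\right]\le q^{mJ}\sqrt{2q/d}+O_k(q^{-1/2})=O_k(q^{-1/2}).\]
Conditioning on $x$ being regular at most doubles this bound. For a regular $x$ we always have $\|O_B\|_*\le2^J$, and $\mathcal D$ fails with probability at most $J^2/q$. Hence $\E\|O_B\|_*=O_k(q^{-1/2})$ for a uniform regular secret.

There are at most $T^J$ sets $B$. By Lemma \ref{lem:cut}, the acceptance probabilities on a random $\rho_x$ and on the maximally mixed state differ by $O_k(T^Jq^{-1/2})$. For a test they differ by at least $\frac13$, so $T=\Omega_k(2^{\ell/(2J)})$. This is at least $2^{c_k\Delta}$ for $\Delta\ge\Delta_k$.
\end{proof}

\subsection{Linear, $k$-copy test for $\QPar_{k,\Delta}$}

The test rescales the $k$ registers so that their quadratic phases cancel, and then collects linear equations by Fourier sampling. Such a cancellation was used for the hidden subgroup problem by Ivanyos, Sanselme and Santha \cite{ISS08}.

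\begin{algorithm}[h]
\caption{One-sided test for $\QPar_{k,\Delta}$, $k$-copy, $O_k(n)$ copies}\label{alg:test}
\begin{algorithmic}
\State \textbf{let} $U_\mu,v_{j,\mu}\in V$ be unknowns, for all monomials $\mu$ and $0\le j\le k-2$.
\For{$4(2k)^k(kmn+2)$ \textbf{times}}
\State \textbf{take} $k$ copies and measure their keys.
\If{all $k$ roles appear}
\State \textbf{order} the copies by role, giving keys $A=(y_1,\ldots,y_k)$ and $\lambda=\lambda(A)$.
\State \textbf{apply} $\ket{w_1,\ldots,w_k}\mapsto\ket{w_1,\ w_2+\lambda_2w_1,\ \ldots,\ w_k+\lambda_kw_1}$.
\State \textbf{measure} registers $2,\ldots,k$ in the standard basis, giving $a_2,\ldots,a_k$.
\State \textbf{measure} register $1$ in the basis $\{d^{-1/2}\sum_w\chi(b\cdot w)\ket w\}_{b\in V}$, giving $b$.
\State \textbf{record} the equation $\tr\sum_\mu\mu(A)\big(b\cdot U_\mu+\sum_{i\ge2}\sum_j\lambda_iy_i^j\,v_{j,\mu}\cdot a_i\big)=0$.
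\EndIf
\EndFor
\State \Return \textsc{accept} if the equations have a solution with $U\ne0$, and \textsc{reject} otherwise.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{th:upper}
Algorithm \ref{alg:test} is a one-sided $k$-copy test for $\QPar_{k,\Delta}$. It uses $O_k(n)$ copies and classically controlled Clifford operations, and for a fixed $k$ it runs in time $\mathrm{poly}(n)$.
\end{theorem}

\begin{proof}
For the complexity, an invertible $\F_2$-linear map is a CNOT circuit, and the Fourier measurement requires only such a map and Hadamard gates. The equations are homogeneous and $\F_2$-linear in $kmr\ell\le kmn$ bits, so the last step is Gaussian elimination.

For perfect completeness, let the input be $\rho_x$ and let $u=U(A)$. Since $\lambda_i\mathrm{ev}_A\in E_{y_i}$, the $k$ registers lie in the $+1$ eigenspace of $C=\bigotimes_iW_{g^{y_i}}(\lambda_iu)$. Write $w_1=w$ and $w_i=\lambda_iw+a_i$ for $i\ge2$. By \eqref{eq:lambda}, the quadratic form $\sum_i\lambda_i^2g^{y_i}$ is zero. Hence \eqref{eq:W} gives, in the new coordinates,
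\[C\ket{w,a_2,\ldots,a_k}=\chi\Big(\sum_{i\ge2}\lambda_i\hat g^{y_i}(u,a_i)\Big)\ket{w+u,a_2,\ldots,a_k}.\]
So the algorithm measures in an eigenbasis of $C$, and every outcome satisfies
\[\tr\Big(b\cdot u+\sum_{i\ge2}\lambda_i\hat g^{y_i}(u,a_i)\Big)=0.\]
The true $U$, together with the vectors defined by $v_{j,\mu}\cdot a=\hat g_j(U_\mu,a)$, therefore solves all equations.

For soundness, let the input be maximally mixed, and fix an assignment with $U\ne0$. An iteration sees all roles with probability at least $(2k)^{-k}$, and then $A$ is uniform in $F_1\times\cdots\times F_k$. By the Schwartz--Zippel lemma, $U(A)=0$ with probability at most $2k^2J/q\le\frac12$. If $U(A)\ne0$, then the equation fails with probability $\frac12$, since $b$ is uniform and independent of the other outcomes. So the assignment survives all iterations with probability at most $e^{-(kmn+2)}$. By a union bound over at most $2^{kmn}$ assignments, the algorithm accepts with probability less than $\frac13$.
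\end{proof}

\begin{corollary}[Memory hierarchy]\label{cor:hier}
For all real $0\le a<b$ and all sufficiently large $n$, there is a family of $n$-qubit states that has a polynomial-time test with at most $bn$ qubits of memory and $O(n)$ copies, while every test with at most $an$ qubits of memory uses $2^{\Omega(n)}$ copies.
\end{corollary}

\begin{proof}
Let $k=\lceil b\rceil+1$, $n'=\lfloor bn/(k-1)\rfloor$ and $\Delta=\min\{n',\lfloor(k-1)n'-an\rfloor\}=\Omega(n)$. Take $\QPar_{k,\Delta}$ on $n'$ qubits, append $n-n'$ maximally mixed qubits, and apply Theorems \ref{th:lower} and \ref{th:upper}.
\end{proof}

\section{Shadow tomography with bounded memory}\label{sec:shadow}

\subsection{Lower bound on the memory}

\begin{theorem}\label{th:shadow-lower}
There is a constant $c>0$ such that for all $n,M\ge2$ there is an explicit list of at most $M$ observables on $n$ qubits with the following property. If $0<\eps\le\frac16$ and $n\le T\le\min\{2^n,M\}^c$, then every $S$-qubit algorithm that performs $\eps$-shadow tomography for the list from $T$ copies satisfies
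\[S\ge\frac{c\,n\log M}{\log T}.\]
If moreover $\log^2T\le c\log M$, then
\[S\ge\frac{c\,n\log M}{\eps^2\log T}.\]
\end{theorem}

We take $c$ to be sufficiently small. We may assume that the range of $T$ is nonempty, and then both $n$ and $\log M$ are at least $1/c$. Set
\[\ell=\Big\lfloor\frac{\min\{n,\log M\}}{16}\Big\rfloor,\quad\nu=n-\ell-1\ge\frac n2,\quad\delta=M^{-1/8},\quad\theta=3\eps,\quad J=\Big\lfloor\frac{\log M}{32\log T}\Big\rfloor\ge1.\]

A random binary string is \emph{$\delta$-biased} if every nontrivial parity character has expectation at most $\delta$ in absolute value. For all $N$ and $b$ there is an explicit multiset of $2^{2b}$ strings of length $N$ whose uniform distribution is $N2^{-b}$-biased \cite{AGHP92}. We use $N=2\nu2^\ell$ and $b=\lfloor\frac14\log M\rfloor$, for which the bias is at most $4nM^{-3/16}\le\delta$. The use of small-bias sets to select Pauli operators goes back to Ambainis and Smith \cite{AS04}.

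\begin{definition}[The observables $G_x$]
Let $x$ be a pair of strings from the above multiset, so there are at most $M$ choices of $x$. For every key $y\in\{0,1\}^\ell$, a separate block of $2\nu$ bits of the first string specifies a $\nu$-qubit Pauli string $P_y$, and a separate bit of the second string specifies a sign $s_y$. Define
\[G_x=\sum_y\proj y\otimes s_y(Z\otimes P_y),\qquad\rho_x=2^{-n}(I+\theta G_x),\]
where $Z$ acts on a single qubit.
\end{definition}

The state $\rho_x$ is keyed, with $O_y=\theta s_y(Z\otimes P_y)$. We have $\Tr(G_x\rho_x)=3\eps$, whereas all the observables have expectation $0$ in the maximally mixed state. So shadow tomography yields a test for $\{\rho_x\}$. From now on $x$ is uniform.

\begin{lemma}\label{lem:bias}
Fix distinct keys and an instrument $\mathcal I$ on at most $T$ data registers, with output dimension $D$. Let $Q$ be its Pauli sample, and let $L$ be the set of registers on whose last $\nu$ qubits $Q$ is the identity. Then $\E\binom{|L|}{j}\le D2^{-nj/4}$ for all $j\ge0$. Moreover, for every family $\mathcal B$ of nonempty sets of at most $J$ registers,
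\[\E_x\Big\|\sum_{B\in\mathcal B}O_B\Big\|_{\mathcal I}^2\le\sum_{B\in\mathcal B}\theta^{2|B|}\Pr[B\subseteq L]+M^{-1/16}.\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:sample}(c) gives $\Pr[B\subseteq L]\le D2^{-\nu|B|}$. Summing over at most $T^j\le2^{nj/4}$ sets of size $j$ proves the first claim.

By Lemma \ref{lem:sample}(a), the left side of the second claim is at most $\sum_{B,B'}\E_x\Gamma(O_B,O_{B'})$. For $B\ne B'$, the value $\Gamma(O_B,O_{B'})$ is a nontrivial character of the second string, multiplied by a function of the first string that is bounded by $1$. Its expectation is thus at most $\delta$. For $B=B'$, the value is $\theta^{2|B|}\E_Q\langle\bigotimes_{t\in B}(Z\otimes P_{y_t}),Q\rangle$. For a fixed $Q$ this commutation sign is, up to a fixed sign, a character of the first string, and the character is nontrivial unless $B\subseteq L$. So the expectation is at most $\theta^{2|B|}\Pr[B\subseteq L]+\delta$. The error terms sum to at most $\delta T^{2J}\le M^{-1/16}$.
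\end{proof}

\begin{proof}[Proof (of Theorem \ref{th:shadow-lower})]
Two keys coincide with probability at most $T^22^{-\ell}$. For distinct keys we apply Lemma \ref{lem:bias} to each of the $T+1$ seminorms in Lemma \ref{lem:cut}. The first one has output dimension $1$, so its expected square is at most $\sum_{j\ge1}2^{-nj/4}+M^{-1/16}$. The other instruments have output dimension $2^S$. Let $\eta$ be the largest value of $\theta^{2J}\E\binom{|L|}J$ over these instruments and all sequences of distinct keys. Since the algorithm yields a test,
\[\frac13\le T^22^{-\ell}+\sqrt{2^{1-n/4}+M^{-1/16}}+T\sqrt{\eta+M^{-1/16}}.\]
For a small $c$ this implies $T\sqrt\eta\ge\frac16$.

If $S\le nJ/8$, then $\eta\le2^{S-nJ/4}\le2^{-n/8}$, which contradicts $T\le2^{cn}$. This proves the first bound.

If $S\le nJ/(32\theta^2)$, then $\eta\le6\cdot2^{-J}$ by Observation \ref{apx:tail}. When $\log^2T\le c\log M$ we have $J\ge\log T/(64c)$, and so $T\sqrt\eta\le\sqrt6\,T^{1-1/(128c)}<\frac16$. This contradiction proves the second bound.
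\end{proof}

\subsection{A nearly matching algorithm}

\begin{theorem}\label{th:shadow-upper}
For every $M\ge2$ observables on $n$ qubits and $0<\eps\le\frac12$, $\eps$-shadow tomography can be performed with $O(n\log M/\eps^2)$ qubits of memory and $O(n\eps^{-4}\log M\log(n/\eps))$ copies.
\end{theorem}

We run the algorithm of \cite{COPW26}, but take a fresh batch of copies for every search. The next lemma is their argument, specialized to a single mistake.

Consider $b$ copies of a purification $\ket\psi$ of $\rho$. Let $N_j$ be the projector $I-\proj\psi$ on copy $j$, and let $N=\sum_jN_j$. For a single-copy operator $0\preceq A\preceq I$, let $A^{[j]}$ be its action on copy $j$, and let $\bar A=\frac1b\sum_jA^{[j]}$. We use the following inequality from \cite[Section 3.1]{COPW26}:
\begin{equation}\label{eq:copw}
\big(\bar A-\Tr(A\rho)I\big)^2\preceq\tfrac9b(N+I).
\end{equation}

\begin{lemma}[Search lemma, see \cite{COPW26}]\label{lem:search}
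Let $0\preceq A_1,\ldots,A_{M}\preceq I$ and reals $z_1,\ldots,z_M$ be given, and let $\gamma_i=\Tr(A_i\rho)-z_i$. There is a measurement of $b=O(\log M/\eps^2)$ copies such that, if $\max_i\gamma_i>\eps$, then with probability at least $\frac12$ it returns an index with $\gamma_i>\eps/2$.
\end{lemma}

\begin{proof}
Let $\beta=4\eps^{-1}\ln(8M)$, take $b\ge\beta$, and let $\phi_i(s)=\arctan\exp(\beta(s-z_i-\frac34\eps))$. For $i=1,2,\ldots$ perform the measurement with Kraus operators $\cos\phi_i(\bar A_i)$ and $\sin\phi_i(\bar A_i)$. On the second outcome, stop and return $i$.

For the analysis, halt after the first index $i^*$ with $\gamma_{i^*}>\eps$. The expectation of $N$ is initially $0$. By Observation \ref{apx:energy}, every step increases it by at most $15\beta^2/b$ times the probability of returning at that step. So it is at most $15\beta^2/b$ at the end.

There are at most $M$ failing branches: returning an $i$ with $\gamma_i\le\eps/2$, or passing $i=i^*$ without returning. Let $\sigma$ be the subnormalized final state of such a branch. On the subspace where $|\bar A_i-\Tr(A_i\rho)|\le\eps/8$, the square of the last Kraus operator is at most $e^{-\beta\eps/4}=1/(8M)$, which bounds the mass of $\sigma$ there. By \eqref{eq:copw}, the remaining mass is at most $576\Tr((N+I)\sigma)/(b\eps^2)$. The failure probability is therefore at most
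\[\frac18+\frac{576}{b\eps^2}\Big(\frac{15\beta^2}b+1\Big),\]
which is below $\frac12$ when $b$ is a sufficiently large multiple of $\log M/\eps^2$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th:shadow-upper})]
We use the online learner of \cite[Theorem 1]{ACHKN18}. It maintains a classical description of a hypothesis state $\omega$, and receives operators $0\preceq A\preceq I$, each followed by an estimate of $\Tr(A\rho)$ to within $\eps/12$. Its prediction $\Tr(A\omega)$ is off by more than $\eps/4$ at most $O(n/\eps^2)$ times.

In every round, run Lemma \ref{lem:search} $O(\log(n/\eps))$ times on the $2M$ operators $A=(I\pm G_i)/2$, with the thresholds $\Tr(A\omega)$. Estimate $\Tr(A\rho)$ for every returned operator to within $\eps/12$, using $O(\eps^{-2}\log(n/\eps))$ single-copy measurements. If some estimate exceeds its threshold by more than $5\eps/12$, then pass this operator and its estimate to the learner. Otherwise stop and output the values $\Tr(G_i\omega)$.

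With probability at least $\frac23$, throughout the first $O(n/\eps^2)$ rounds all estimates are accurate, and every round that has a gap above $\eps$ finds a gap above $\eps/2$. In this event every update is a mistake of the learner, so the algorithm stops within these rounds (we abort it otherwise). When it stops, all outputs are accurate to within $2\eps$. Rescaling $\eps$ completes the proof, as only one batch is stored at any time.
\end{proof}

\begin{thebibliography}{HMRRS10}
\small

\bibitem[Aar18]{Aar18} S.~Aaronson. Shadow tomography of quantum states. STOC 2018.

\bibitem[ACHKN18]{ACHKN18} S.~Aaronson, X.~Chen, E.~Hazan, S.~Kale and A.~Nayak. Online learning of quantum states. NeurIPS 2018.

\bibitem[AF23]{AF23} T.~Adar and E.~Fischer. Refining the adaptivity notion in the Huge Object model. arXiv:2306.16129.

\bibitem[AGHP92]{AGHP92} N.~Alon, O.~Goldreich, J.~H{\aa}stad and R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures \& Algorithms} 3(3), 1992.

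\bibitem[AS04]{AS04} A.~Ambainis and A.~Smith. Small pseudo-random families of matrices: derandomizing approximate quantum encryption. RANDOM 2004.

\bibitem[AS26]{AS26} S.~Arunachalam and L.~Schatzki. Optimal stabilizer testing and learning with limited quantum memory. arXiv:2607.02444.

\bibitem[BDH+92]{BDH92} C.~Blundo, A.~De Santis, A.~Herzberg, S.~Kutten, U.~Vaccaro and M.~Yung. Perfectly-secure key distribution for dynamic conferences. CRYPTO 1992.

\bibitem[CCHL21a]{CCHL21a} S.~Chen, J.~Cotler, H.-Y.~Huang and J.~Li. Exponential separations between learning with and without quantum memory. FOCS 2021, arXiv:2111.05881.

\bibitem[CCHL21b]{CCHL21b} S.~Chen, J.~Cotler, H.-Y.~Huang and J.~Li. A hierarchy for replica quantum advantage. arXiv:2111.05874.

\bibitem[CGY24]{CGY24} S.~Chen, W.~Gong and Q.~Ye. Optimal tradeoffs for estimating Pauli observables. arXiv:2404.19105.

\bibitem[COPW26]{COPW26} S.~Chen, R.~O'Donnell, A.~Pelecanos and J.~Wright. Online shadow tomography matching the classical bounds. arXiv:2607.29686.

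\bibitem[FK18]{FK18} M.~Forbes and Z.~Kelley. Pseudorandom generators for read-once branching programs, in any order. FOCS 2018.

\bibitem[HKP21]{HKP21} H.-Y.~Huang, R.~Kueng and J.~Preskill. Information-theoretic bounds on quantum advantage in machine learning. \emph{Physical Review Letters} 126, 2021.

\bibitem[HMRRS10]{HMRRS10} S.~Hallgren, C.~Moore, M.~R\"otteler, A.~Russell and P.~Sen. Limitations of quantum coset states for graph isomorphism. \emph{Journal of the ACM} 57(6), 2010.

\bibitem[ISS08]{ISS08} G.~Ivanyos, L.~Sanselme and M.~Santha. An efficient quantum algorithm for the hidden subgroup problem in nil-2 groups. LATIN 2008.

\bibitem[NTGK25]{NTGK25} J.~N\"oller, V.~T.~Tran, M.~Gachechiladze and R.~Kueng. An infinite hierarchy of multi-copy quantum learning tasks. arXiv:2510.08070.

\bibitem[Ren05]{Ren05} R.~Renner. \emph{Security of Quantum Key Distribution}. PhD thesis, ETH Zurich, 2005.

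\bibitem[TS26]{TS26} Y.~Tao and H.~Shen. Structural lower bounds for quantum property estimation with persistent memory. arXiv:2611.05792.

\bibitem[YLD25]{YLD25} Q.~Ye, Z.~Liu and D.-L.~Deng. Exponential advantage from one more replica in estimating nonlinear properties of quantum states. arXiv:2509.24000.

\bibitem[YS21]{YS21} J.~Yirka and Y.~Suba\c{s}\i. Qubit-efficient entanglement spectroscopy using qubit resets. \emph{Quantum} 5, 2021.

\end{thebibliography}

\appendix
\section{Calculations}

\begin{observation}\label{apx:tail}
Let $n\ge8$, $0<\theta\le\frac12$ and $0\le S\le nJ/(32\theta^2)$. If a random set $L$ satisfies $\E\binom{|L|}j\le2^{S-nj/4}$ for all $j\ge0$, then $\theta^{2J}\E\binom{|L|}J\le6\cdot2^{-J}$.
\end{observation}

\begin{proof}
Let $K=\lceil4S/n\rceil$ and $z=4\theta^2\le1$, so that $zK\le J/2+1$. For $i\ge0$ we have $\Pr[|L|\ge K+i]\le\E\binom{|L|}{K+i}\le4^{-i}$. Since $z^J\binom{|L|}J\le(1+z)^{|L|}$,
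\[\theta^{2J}\E\binom{|L|}J\le4^{-J}\E(1+z)^{|L|}\le4^{-J}(1+z)^K\sum_{i\ge0}2^i4^{-i}\le2\cdot4^{-J}e^{J/2+1}\le6\cdot2^{-J}.\qedhere\]
\end{proof}

\begin{observation}[see \cite{COPW26}]\label{apx:energy}
Let $\phi(s)=\arctan e^{\beta(s-s_0)}$ with $0<\beta\le b$, and let $\Phi=\phi(\bar A)$. Then
\[(\cos\Phi)N(\cos\Phi)+(\sin\Phi)N(\sin\Phi)-N\preceq\frac{15\beta^2}b\sin^2\Phi.\]
\end{observation}

\begin{proof}
Fix $j$, and let $A'=\bar A-A^{[j]}/b$ and $\Lambda=\Phi-\phi(A')$. The operator $A'$ commutes with both $\bar A$ and $N_j$, so
\[(\cos\Phi)N_j(\cos\Phi)+(\sin\Phi)N_j(\sin\Phi)=\tfrac12\sum_\pm e^{\pm i\Phi}N_je^{\mp i\Phi}=\tfrac12\sum_\pm e^{\pm i\Lambda}N_je^{\mp i\Lambda}.\]
Restrict to an eigenspace of $A'$, with eigenvalue $s$. By Taylor's theorem, the last expression differs from $N_j$ by at most $2\|\Lambda\|^2$ in norm. On this eigenspace the spectrum of $\bar A$ lies in $[s,s+1/b]$. Since $0\le\phi'\le\beta\sin\phi$ and $0\le(\ln\sin\phi)'\le\beta\le b$, we get $\|\Lambda\|\le(e\beta/b)\sin\phi(s)$, and also $\sin^2\phi(s)\,I\preceq\sin^2\Phi$. So the contribution of $N_j$ is at most $2e^2(\beta/b)^2\sin^2\Phi$. Summing over the $b$ copies proves the claim.
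\end{proof}

\end{document}
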